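\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Qc}{\mathcal{Q}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Tc}{\mathcal{T}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{\ii\partial\bar\partial}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}
\DeclareMathOperator\dist{dist}

\begin{document}

\title[Hilbert's 17th problem for convex polynomials]{Hilbert's 17th problem and exact relaxation in polynomial degree for convex polynomials}
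\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the degree in which sums of squares certify exactly the infimum of a
polynomial. We show that every non-negative convex polynomial of degree $d$ in
$n$ variables is a quotient of two sums of squares whose degrees are bounded
by a fixed polynomial in $n$ and $d$. We deduce that every strictly feasible
convex polynomial program has an exact semidefinite relaxation, with a
multiplier, of polynomial order. This order does not depend on the
coefficients or on the number of constraints. The feasible set may be
unbounded, the minimizers may be degenerate, and the infimum need not be
attained. The proof rests on a criterion which applies to all polynomials:
the least degree in Hilbert's 17th problem for $f$ is, up to polynomial
factors, the least degree of a real rational map on $y^2+f=0$ under which no
path from a point to its conjugate has a small image.
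\end{abstract}

\maketitle

\section{Introduction}

We are interested in exact certificates for the optimization problem
\begin{eqnarray}\label{problem}
f^*\ =\ \inf_{x\in\R^n} && f(x)\\
s.t. && g_1(x)\ge 0,\ \ldots,\ g_k(x)\ge 0,\nonumber
\end{eqnarray}
where $f,g_1,\ldots,g_k\in\R[\xx]=\R[x_1,\ldots,x_n]$ have degree at most $d$.
The feasible set is denoted by $S$.

The hierarchy of \cite{Las01} bounds $f^*$ from below by means of sums of
squares of increasing degree. It is called \emph{exact} when some finite order
gives $f^*$. Two questions arise:
\begin{enumerate}
\item Which hierarchies are exact without compactness or genericity assumptions?
\item At which order does exactness occur? In particular, can this order be
polynomial in $n$ and $d$, whatever the coefficients?
\end{enumerate}

One answer to the first question is to add the equations of the critical
points, as in \cite{NDS,Nie13}. In \cite{AM}, which is our starting point, the
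hierarchy built on the Karush--Kuhn--Tucker ideal is shown to reach the least
critical value with no regularity assumption. The order is not estimated.

A second answer is to allow a multiplier. By Artin's solution of Hilbert's
17th problem \cite{Artin}, if $f\ge0$ on $\R^n$, then $hf$ is a sum of squares
for some non-zero sum of squares $h$. In \cite{LPR}, the degree of $h$ is
bounded by a tower of five exponentials in $n$ and $d$. In \cite{BGP},
quartics are constructed for which it grows linearly with $n$. For positive
definite forms, \cite{Rez95} and \cite{FF} give bounds which are polynomial in
$n$, but involve the ratio between the maximum and the minimum on the sphere.
Similarly, the bound of \cite{Huang} on the order of exactness of Lasserre's
hierarchy involves the constants in the second order optimality conditions.

The second question is already present when $f$ is convex and the $g_j$ are
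concave. For sos-convex data, the first relaxation is exact \cite{HN,Las09}.
But there are convex forms which are not sums of squares
\cite{Blekherman,Saunderson}. In \cite{dKL}, Lasserre's hierarchy is proved to
be exact for compact convex programs with a definite Hessian at the minimizer,
and it is shown that the order cannot be bounded in terms of $n$ and $d$. For
a convex \emph{form}, John's ellipsoid theorem and \cite{Rez95} give a
multiplier of degree $n^{O(d)}$. This argument does not extend to
inhomogeneous polynomials, whose sublevel sets change shape over an unbounded
range of levels.

\medskip
\noindent\textbf{Contributions.}
We answer the second question positively for convex problems. We prove the
following results:
\begin{itemize}
\item Every non-negative convex polynomial has a multiplier of degree
$(nd)^{O(1)}$ in Hilbert's 17th problem (Theorem \ref{thm:main}).
\item Every strictly feasible convex program has an exact relaxation of order
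$(nd)^{O(1)}$, which uses neither critical point equations nor products of
constraints (Theorem \ref{thm:program}). Infeasible systems of strict convex
inequalities are refuted in the same degree (Theorem \ref{thm:alternative}).
\item For an arbitrary polynomial $f$, the least degree of a multiplier is
determined, up to a factor $O(n^2)$ and a term $O(n^2d)$, by a separation
property of the complex variety $y^2+f=0$ (Theorem \ref{thm:criterion}).
\item The sublevel sets of a convex polynomial are described, at all levels
and with polynomial distortion, by polynomially many systems of weighted
linear coordinates (Lemma \ref{lem:split} and Proposition \ref{prop:box}).
\end{itemize}
We do not settle whether a polynomial bound holds for \emph{all} non-negative
polynomials; Theorem \ref{thm:criterion} reduces this to a geometric problem.
Our exponents are large and have not been optimized. The results concern
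certificates; for fast algorithms in convex polynomial programming, see
\cite{SSW}.

Several of our tools have a history. Operators on Bergman spaces are used to
produce Hermitian sums of squares in \cite{CDA,Varolin}. The estimate
\eqref{eq:skoda} is a form of Skoda's division theorem \cite{Skoda}, and the
cut-off argument in Theorem \ref{thm:criterion} is the usual construction of
peak sections (see \cite{Tian}). Weighted coordinates for the germ of a convex
function of finite type are due to Schulz \cite{Schulz}, and coordinates
adapted to one level at a time appear in \cite{McNeal}. Section
\ref{sec:convex} gives a version of these which is uniform in the level and in
the coefficients.

\medskip
\noindent\textbf{Content.}
Section \ref{sec:prelim} sets the notation and states the classical estimates
that we use. Section \ref{sec:rep} contains the general criterion. Section
\ref{sec:convex} describes the sublevel sets of convex polynomials. The degree
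bound is proved in Section \ref{sec:finite} and applied in Section
\ref{sec:cons}. We end with examples in Section \ref{sec:ex}.

\section{Multipliers, varieties and classical estimates}\label{sec:prelim}

Throughout the paper, $d\ge4$ is an even integer which bounds the degree of
the data. The letter $C$ denotes absolute constants, which may change from
line to line.

\subsection{Multipliers and relaxation}
Let $\Sigma_t$ be the cone of sums of squares of real polynomials of degree at
most $t$. It is a closed cone.

\begin{defn}
For $f\in\R[\xx]$, let $\mu(f)$ be the least $t$ for which there is
$h\in\Sigma_t\setminus\{0\}$ such that $hf$ is a sum of squares. We set
$\mu(f)=\infty$ if there is no such $t$.
\end{defn}

\begin{remark}\label{rem:closed}
The number $\mu(f)$ is invariant under translations, and $\mu(f+c)\le\mu(f)$
for constants $c\ge0$. Among polynomials of bounded degree, the condition
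$\mu(f)\le t$ is closed. Indeed, we can normalize the multipliers of a
convergent sequence to have norm one and extract a convergent subsequence.
\end{remark}

\begin{defn}
Let $\Qc_t=\Sigma_t+\sum_j g_j\,\Sigma_{t-d/2}$. The relaxation of order $t$
with multiplier of Problem \eqref{problem} is
\[
f_t^{mul}=\sup\{\gamma\in\R\mid h\,(f-\gamma)\in\Qc_t
\text{ for some } h\in\Sigma_{t-d/2}\setminus\{0\}\}.
\]
\end{defn}

For fixed $\gamma$, this is a semidefinite feasibility problem, in which the
Gram matrix of $h$ is required to have trace one. If $S$ is the closure of its
interior, then $h>0$ on a dense subset of $S$, so that $f_t^{mul}\le f^*$.

\subsection{The double cover}
Let $f\neq0$ have degree at most $d$. A \emph{chart} of $f$ is a set
\[
\Omega=\{(z,y)\in\C^n\times\C\mid y^2+f(z)=0,\ f(z)\,w(z)\ne0\},
\qquad w\in\R[\xx]\setminus\{0\}.
\]
It is a smooth affine variety, on which $z$ gives local coordinates. We denote
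by $dV$ the pull-back of the Lebesgue measure of $\C^n$. The chart is stable
under $y\mapsto-y$ and under the conjugation $p\mapsto\bar p$. We consider the
following spaces of functions on $\Omega$:
\[
\Ac_D=\{b(z)+a(z)\,y\mid a,b\in\R[\xx],\ \deg b\le D,\ \deg a\le D-d/2\}.
\]
We have $\Ac_D\Ac_{D'}\subset\Ac_{D+D'}$, and the elements of $\Ac_D$ are
$O((1+|z|^2)^{D/2})$.

\begin{defn}
A \emph{real map of degree $D$} on $\Omega$ is a vector
$\Phi=(\Phi_1,\ldots,\Phi_N)$ of elements of $\Ac_D$ with no common zero on
$\Omega$. The number $N$ is arbitrary.
\end{defn}

Such a map satisfies $\Phi(\bar p)=\overline{\Phi(p)}$. We regard it as a map
to the projective space, which is equipped with the chordal distance
\[
\dist(u,v)=\Big(1-\frac{|\<u,v\>|^2}{|u|^2|v|^2}\Big)^{1/2}.
\]
As $1-\dist^2$ is multiplicative for tensor products, we have
\begin{equation}\label{eq:tensor}
\dist(u\otimes u',v\otimes v')\ge\dist(u,v).
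\end{equation}

\subsection{Classical estimates}
If $\theta$ is a K\"ahler form and $\alpha$ is a $(0,1)$-form, then
$|\alpha|^2_\theta$ is the least function $H$ such that
$\ii\,\bar\alpha\wedge\alpha\le H\theta$. The next statement is H\"ormander's
theorem for $(n,1)$-forms on a Stein manifold, applied to
$dz_1\wedge\cdots\wedge dz_n\wedge\alpha$.

\begin{thm}[\cite{Hormander,Demailly}]\label{thm:hormander}
Let $\theta$ be a K\"ahler form on $\Omega$, and let $\varphi$ be a locally
integrable plurisubharmonic function with $\ddb\varphi\ge\theta$. Let $\alpha$
be a smooth $\db$-closed $(0,1)$-form. Then there is a smooth function $u$
such that $\db u=\alpha$ and
\[
\int_\Omega|u|^2e^{-\varphi}dV\le\int_\Omega|\alpha|_\theta^2e^{-\varphi}dV,
\]
provided that the right-hand side is finite.
\end{thm}

We also use three classical facts.
\begin{itemize}
\item \textbf{Markov's inequality.} If a univariate polynomial of degree at
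most $d$ is bounded by $1$ in absolute value on an interval of length $l$,
then its $k$-th derivative is bounded by $(2d^2/l)^k$ on this interval.
\item \textbf{John's theorem.} A norm on $\R^n$ lies between $N$ and
$\sqrt n\,N$ for some Euclidean norm $N$.
\item \textbf{Auerbach's lemma.} A finite dimensional real normed space has
linear coordinates $\ell_k$ such that
$\max_k|\ell_k(x)|\le\|x\|\le\sum_k|\ell_k(x)|$.
\end{itemize}

\section{Representation of non-negative polynomials}\label{sec:rep}

In this section, $f\ne0$ is any polynomial of degree at most $d$, $\Omega$ is
a chart of $f$, and $\Phi$ is a real map of degree $D\ge1$ on $\Omega$. For an
integer $m\ge1$, we set
\[
\omega=\ddb\log|\Phi|^2,\qquad
\varphi_m=m\log|\Phi|^2+(n+1)\log(1+|z|^2).
\]
The form $\ddb\varphi_m$ is K\"ahler. Let $\Hc_m$ be the space of holomorphic
functions in $L^2(\Omega,e^{-\varphi_m}dV)$. It contains the functions
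$\Phi_k^m$, so its elements have no common zero. For $p\in\Omega$, the
reproducing kernel $K_p^m\in\Hc_m$ is defined by $s(p)=\<s,K_p^m\>$.

\begin{lem}\label{lem:poly}
$y\,\Hc_m\subset\Ac_{mD+d/2}\otimes\C$. In particular, $\Hc_m$ is finite
dimensional.
\end{lem}
\begin{proof}
For $s\in\Hc_m$, we have $ys=b+ay$ with
\[
a=\tfrac12\big(s(z,y)+s(z,-y)\big),\qquad
b=\tfrac y2\big(s(z,y)-s(z,-y)\big).
\]
These are holomorphic functions of $z$ outside a hypersurface of $\C^n$. They
are square integrable for the weights $(1+|z|^2)^{-mD-n-1}$ and
$(1+|z|^2)^{-mD-d/2-n-1}$ respectively. Being locally square integrable, they
extend to entire functions. The monomials are orthogonal for radial weights,
so that $a$ and $b$ are polynomials of degree at most $mD$ and $mD+d/2$.
\end{proof}

We first show that an approximate relation between squares can be turned into
an exact one, at a cost which is linear in $n$.

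\begin{prop}\label{prop:exact}
If $|\sum_k\Phi_k^2|\le\frac12|\Phi|^2$ on $\Omega$, then
$\mu(f)\le(8n+1)D$.
\end{prop}
\begin{proof}
Let $m=8n+1$, and let $\Pi$ be the orthogonal projection of
$L^2(e^{-\varphi_{m-1}}dV)$ onto $\Hc_{m-1}$. Let $A_k:\Hc_{m-1}\to\Hc_m$ be
the multiplication by $\Phi_k$. For $s\in\Hc_m$, we set
$v=s\,\overline\Phi/|\Phi|^2$. Then
\[
A_k^*s=\Pi v_k,\qquad\|v\|=\|s\|,
\]
where the norm of $v$ is taken for the weight $\varphi_{m-1}$.

The forms $\alpha_k=\db(\overline\Phi_k/|\Phi|^2)$ satisfy
$\sum_k\ii\,\bar\alpha_k\wedge\alpha_k=\omega/|\Phi|^2$. Taking the trace with
respect to $\theta=\ddb\varphi_{m-1}\ge8n\,\omega$, we get
$\sum_k|\alpha_k|^2_\theta\le1/(8|\Phi|^2)$. As $\db v_k=s\,\alpha_k$, Theorem
\ref{thm:hormander} yields
\begin{equation}\label{eq:skoda}
\|v-\Pi v\|^2\le\tfrac18\|s\|^2.
\end{equation}

Consider the matrix $\Theta$ with entries
$\Theta_{kl}=(\overline\Phi_k\Phi_l-\Phi_k\overline\Phi_l)/|\Phi|^2$. It is
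the difference of the orthogonal projections onto the lines spanned by
$\overline\Phi$ and by $\Phi$. Hence it is Hermitian of norm at most $1$, and
at every point
\[
v^*\Theta v=\Big(1-\frac{|\sum_k\Phi_k^2|^2}{|\Phi|^4}\Big)|v|^2
\ge\tfrac34|v|^2.
\]
Let $T_{kl}$ be the operator $u\mapsto\Pi(\Theta_{kl}u)$ on $\Hc_{m-1}$, and
let $G=\sum_{k,l}A_kT_{kl}A_l^*$. By \eqref{eq:skoda},
\[
\<Gs,s\>=\int_\Omega(\Pi v)^*\Theta\,(\Pi v)\,e^{-\varphi_{m-1}}dV
\ge\Big(\frac34-\frac2{\sqrt8}\Big)\|s\|^2 .
\]
Thus $G$ is positive definite, and $G=\sum_j\<\cdot,s_j\>s_j$ for some basis
$(s_j)$ of $\Hc_m$.

On the other hand, $A_k^*K^m_p=\overline{\Phi_k(p)}K_p^{m-1}$ and
$T_{kl}=-T_{lk}$. Therefore, for all $p\in\Omega$,
\[
\sum_js_j(p)\overline{s_j(\bar p)}=\<GK^m_{\bar p},K^m_p\>
=\sum_{k,l}\Phi_k(p)\Phi_l(p)\<T_{kl}K^{m-1}_{\bar p},K^{m-1}_p\>=0 .
\]
By Lemma \ref{lem:poly}, $ys_j=s_j'+\ii s_j''$ with
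$s_j',s_j''\in\Ac_{mD+d/2}$. After multiplication by $y^2$, the last identity
reads $\sum_j(s_j'^2+s_j''^2)=0$. We have thus found a relation
$\sum_i(b_i+a_iy)^2=0$ with real polynomials $a_i,b_i$, not all zero, and
$\deg a_i\le mD$. Its even part in $y$ is
\[
\sum_ib_i^2=f\sum_ia_i^2 .
\]
The $a_i$ are not all zero, since otherwise the $b_i$ would vanish too.
\end{proof}

The main result of this section weakens the hypothesis considerably. The map
$\Phi$ may now take the same value at $p$ and $\bar p$. It only has to move
along the way from one to the other.

\begin{defn}
Let $0<\delta\le1$. The map $\Phi$ is \emph{$\delta$-separating} if, for every
continuous path $\gamma$ in $\Omega$ which joins a point to its conjugate, the
image $\Phi(\gamma)$ has diameter at least $\delta$.
\end{defn}

\begin{thm}\label{thm:criterion}
Let $f\ne0$ be a polynomial of degree at most $d$.
\begin{enumerate}
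\item If a chart of $f$ has a $\delta$-separating real map of degree $D\ge1$,
then $\mu(f)\le C\,(n^2D\,\delta^{-2}+nd)$.
\item If $\mu(f)<\infty$, then a chart of $f$ has a $1$-separating real map of
degree $\mu(f)+d/2$.
\end{enumerate}
\end{thm}
\begin{proof}
We start with the second point. Let $h=\sum a_i^2\ne0$ and $hf=\sum b_i^2$. On
the chart where $fh\neq0$, the vector $\Phi=(b_i,a_iy)_i$ satisfies
$\<\Phi(p),\Phi(\bar p)\>=\sum_k\Phi_k(p)^2=0$. Hence it is $1$-separating.

For the first point, we replace $\Phi$ by $\Phi\otimes(1,z_1,\ldots,z_n)$. The
new map has degree $D+1$, it is $\delta$-separating by \eqref{eq:tensor}, and
it is not projectively constant on any open set. We fix $p\in\Omega$ and set
\[
r(q)=\dist(\Phi(q),\Phi(p))^2,\qquad\epsilon=\delta^2/4 .
\]
The function $\log r+\log|\Phi|^2$ is, up to a constant,
$\log|\Phi\wedge\Phi(p)|^2$, which is plurisubharmonic. In affine coordinates
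$w$ centred at $\Phi(p)$, we have $r=|w|^2/(1+|w|^2)$. These two remarks give
\begin{equation}\label{eq:r}
\ddb\log r\ge-\omega,\qquad\ii\,\partial r\wedge\db r\le r\,\omega .
\end{equation}
Let $U$ be the connected component of $\{r<\epsilon\}$ which contains $p$, and
let $U'$ be its conjugate. These sets are disjoint. Otherwise, $U$ would
contain a path joining two conjugate points, and its image would have diameter
less than $\delta$.

We fix two smooth functions $\beta$ and $\chi_0$ on $\R$ such that
\begin{itemize}
\item $0\le\beta'\le1$, $\beta=0$ on $[-2,\infty)$, and $\beta'=1$ on
$(-\infty,-3]$;
\item $0\le\chi_0\le1$, $\chi_0=1$ on $(-\infty,\frac14]$, and $\chi_0=0$ on
$[\frac12,\infty)$.
\end{itemize}
We set $\psi=n\beta(\log(r/\epsilon))$ and $\chi=\chi_0(r/\epsilon)$ on $U$,
and extend them by zero. This creates no singularity, because
$U\cap\{r\le\epsilon/2\}$ is closed in $\Omega$. Let
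$\Psi(q)=\psi(q)+\psi(\bar q)$. Then $\Psi\le0$, $\Psi=0$ on the support of
$d\chi$, and $e^{-\Psi}$ is not integrable near $p$, nor near $\bar p$. By
\eqref{eq:r},
\[
\ddb\Psi\ge-\frac{Cn}{\epsilon}\,\omega,\qquad
\ii\,\partial\chi\wedge\db\chi\le\frac C\epsilon\,\omega .
\]
Hence there is an integer $m\le Cn/\delta^2$, independent of $p$, such that
the form $\theta=\frac12\ddb\varphi_m$ satisfies
$\ddb(\varphi_m+\Psi)\ge\theta$ and $|\db\chi|_\theta\le\frac1{10}$.

Let $s=K_p^m/\|K_p^m\|$. We apply Theorem \ref{thm:hormander} with the weight
$\varphi_m+\Psi$, and obtain $u$ such that
\[
\db u=s\,\db\chi,\qquad
\int_\Omega|u|^2e^{-\varphi_m-\Psi}dV\le\frac1{100}.
\]
The function $u$ vanishes at $p$ and at $\bar p$, since this integral is
finite. So $\tilde s=\chi s-u$ belongs to $\Hc_m$ and satisfies
\[
\|\tilde s\|\le\tfrac{11}{10},\qquad
\<\tilde s,K^m_p\>=\|K^m_p\|,\qquad\<\tilde s,K^m_{\bar p}\>=0 .
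\]
It follows that the sine of the angle between $K_p^m$ and $K^m_{\bar p}$ is at
least $10/11$. In particular,
\begin{equation}\label{eq:angle}
|\<K^m_{\bar p},K^m_p\>|\le\tfrac12\|K^m_p\|\,\|K^m_{\bar p}\|.
\end{equation}

The map which sends $s$ to $q\mapsto\overline{s(\bar q)}$ is an antiunitary
involution of $\Hc_m$. Let $(e_j)$ be an orthonormal basis of vectors fixed by
it. Then \eqref{eq:angle} says that
$|\sum_je_j(p)^2|\le\frac12\sum_j|e_j(p)|^2$, and this holds for all
$p\in\Omega$. By Lemma \ref{lem:poly}, $(ye_j)_j$ is a real map of degree
$m(D+1)+d/2$. We conclude by applying Proposition \ref{prop:exact} to this map.
\end{proof}

\section{Sublevel sets of convex polynomials}\label{sec:convex}

We now study the geometry which will provide a separating map. We write $f_j$
for the homogeneous part of degree $j$ of $f$.

\begin{defn}
A convex polynomial $f$ of degree $d$ is \emph{normalized} if $f\ge0$,
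$f(0)=0$, and the forms $f_2$ and $f_d$ are positive definite.
\end{defn}

In this section, $f$ is convex and normalized. It is then positive outside the
origin, and its sublevel sets are compact.

\subsection{The norm at a given level}
Let $F(x)=f(x)+f(-x)$. For $t\in\R$, let $\|\cdot\|_t$ be the norm on $\R^n$
whose unit ball is $\{F\le e^t\}$. We extend it to $\C^n$ by
$\|z\|_t=\max_\vartheta\|\re(e^{\ii\vartheta}z)\|_t$. The \emph{level} of
$z\ne0$ is
\[
\sigma(z)=\log\max_\vartheta F(\re(e^{\ii\vartheta}z)).
\]
It depends continuously on $z$, and $\|z\|_{\sigma(z)}=1$. For $x\in\R^n$, we
also set
\[
M_t(x)=\max_{j=2,4,\ldots,d}\big(|f_j(x)|\,e^{-t}\big)^{1/j}.
\]

\begin{lem}\label{lem:norm}
Let $x\in\R^n$, $z\in\C^n\setminus\{0\}$, $s\ge0$ and $Q\ge1$.
\begin{enumerate}
\item $d^{-2}M_t(x)\le\|x\|_t\le2M_t(x)$.
\item $e^{-s}\|z\|_t\le\|z\|_{t+s}\le\min(1,2d^2e^{-s/d})\,\|z\|_t$.
\item If $Q^{-1}\le\|z\|_t\le Q$, then $|t-\sigma(z)|\le d\log(2d^2Q)$.
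\end{enumerate}
\end{lem}
\begin{proof}
If $\|x\|_t\le1$, then $F(ax)=2\sum_{j\text{ even}}f_j(x)a^j$ lies in
$[0,e^t]$ for $a\in[-1,1]$. Markov's inequality gives $M_t(x)\le d^2$. If
$M_t(x)\le\frac12$, then $F(x)\le2e^t\sum_{k\ge1}4^{-k}\le e^t$. This proves
the first point. The second follows from the first, from
$F(e^{-s}x)\le e^{-s}F(x)$ and from $M_{t+s}\le e^{-s/d}M_t$. The third is
obtained by applying the second between the levels $t$ and $\sigma(z)$.
\end{proof}

\begin{lem}\label{lem:positive}
Let $x,v\in\R^n$ with $x\neq0$, and let $t=\log f(x)$. Then
$1\le\|x\|_t\le4d^2$. If $\|v\|_t\le1/(32d^4)$, then
$|f(x+\ii v)-f(x)|\le\frac12f(x)$.
\end{lem}
\begin{proof}
Let $K=\{f\le e^t\}$. For $u\in K$, the polynomial $a\mapsto f(au)$ takes its
values in $[0,e^t]$ on $[0,1]$. Markov's inequality at $a=0$ gives
$M_t(u)\le2d^2$, so that $\|x\|_t\le4d^2$. Moreover $\|x\|_t\ge1$, since
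$F(x)\ge e^t$.

Let $\epsilon=1/(4d^2)$. Markov's inequality at $a=1$ gives
$f((1+\epsilon)u)\le e^{t+1/2}\le2e^t$. The convex set $K$ contains $x$ and
the unit ball of $\|\cdot\|_t$. With $w=32d^4v$, the point $x+a\epsilon w$
therefore lies in $(1+\epsilon)K$ for $a\in[-1,1]$. So the polynomial
$a\mapsto f(x+a\epsilon w)$ is bounded by $2e^t$ on $[-1,1]$. We bound its
derivatives at $0$ by Markov's inequality and evaluate it at $a=\ii/(8d^2)$.
This gives $|f(x+\ii v)-f(x)|\le2e^t(e^{1/8}-1)\le e^t/2$.
\end{proof}

\subsection{The breakpoints}
For $x\ne0$, the function $t\mapsto\log M_t(x)$ is convex and piecewise
affine. We write its right derivative as $-1/j_t(x)$. Then
$j_t(x)\in\{2,4,\ldots,d\}$ is a non-decreasing function of $t$, and it is an
index at which the maximum defining $M_t(x)$ is attained. The next lemma
controls these exponents for all directions at once. We set
\[
\kappa=2d^2\sqrt n,\qquad\Delta=2d^2\log\kappa .
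\]

\begin{lem}\label{lem:split}
There is a set $Z\subset\R$ of at most $nd/2$ points with the following
property. For each connected component $J$ of $\R\setminus Z$, there is a
decomposition $\R^n=E_2\oplus E_4\oplus\cdots\oplus E_d$ such that
\begin{equation}\label{eq:pure}
M_t(x)=(|f_j(x)|\,e^{-t})^{1/j}
\end{equation}
for all $x\in E_j$ and all $t\in J$ at distance more than $\Delta$ from $Z$.
\end{lem}
\begin{proof}
For $m\in\Z$, let $W_m=[m\Delta,(m+1)\Delta)$. By John's theorem and Lemma
\ref{lem:norm}, there is a Euclidean norm $N_m$ with
$N_m\le M_{m\Delta}\le\kappa N_m$. For $x\neq0$, the number
\[
\rho_m(x)=\Delta^{-1}\log\big(N_m(x)/N_{m+1}(x)\big)
\]
differs from the mean of $1/j_t(x)$ over $W_m$ by at most $1/(2d^2)$.

We choose a basis which is orthogonal for both $N_m$ and $N_{m+1}$. For
$j=4,6,\ldots,d$, let $V^+_{j,m}$ be spanned by the basis vectors for which
$\rho_m<1/(j-1)$, and let $V^-_{j,m}$ be spanned by the others. By
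orthogonality, $\rho_m<1/(j-1)$ on $V^+_{j,m}\setminus\{0\}$, and
$\rho_m\ge1/(j-1)$ on $V^-_{j,m}\setminus\{0\}$. The number $1/(j-1)$ is at
distance at least $1/d^2$ from $1/j$ and from $1/(j-2)$. Hence:
\begin{itemize}
\item if $x\in V^+_{j,m}\setminus\{0\}$, then $j_t(x)\ge j$ for some
$t\in W_m$, and so for all larger $t$;
\item if $x\in V^-_{j,m}\setminus\{0\}$, then $j_t(x)<j$ for some $t\in W_m$,
and so for all smaller $t$.
\end{itemize}
For $m<m'$, we deduce that $V^+_{j,m}\cap V^-_{j,m'}=0$, so that
$\dim V^+_{j,m}\le\dim V^+_{j,m'}$. Let $Z$ be the set of points $m\Delta$ such
that $\dim V^+_{j,m-1}<\dim V^+_{j,m}$ for some $j$. It has at most $nd/2$
elements.

Let $J$ be a bounded component, and let $W_m$ and $W_{m'}$ be the first and
the last interval meeting $J$. If $m=m'$, there is nothing to prove.
Otherwise, we set $V_j^+=V^+_{j,m}$ and $V_j^-=V^-_{j,m'}$, together with
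$V_2^+=V^-_{d+2}=\R^n$ and $V_2^-=0$. The dimensions are constant on $J$, so
that $\R^n=V_j^+\oplus V_j^-$ for $j=2,4,\ldots,d$. We define
$E_j=V_j^+\cap V^-_{j+2}$. As $V_j^-\subset V^-_{j+2}$, we have
$V^-_{j+2}=V^-_j\oplus E_j$, and hence $\R^n=\bigoplus_jE_j$. If
$x\in E_j\setminus\{0\}$ and $t$ lies between $W_m$ and $W_{m'}$, then
$j_t(x)=j$, which gives \eqref{eq:pure}.

Since $f_2$ is positive definite, $j_t$ is identically $2$ for $t$ small
enough. Thus $V^-_{4,m}=\R^n$ on the first component, where we take
$E_2=\R^n$. Since $f_d$ is positive definite, $V^+_{d,m}=\R^n$ on the last
component, where we take $E_d=\R^n$.
\end{proof}

\subsection{Weighted coordinates}
We need the spaces $E_j$ to be well separated for the norm $\|\cdot\|_t$. This
comes from the supporting hyperplanes of the unit ball and from a divisibility
argument. We set
\[
\Lambda'=d^2\log\big(10d^4(4d^4)^d\big),\qquad
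\Lambda=\Delta+\Lambda',\qquad P=2nd^4 .
\]
For a component $J$ of $\R\setminus Z$, let $J^\circ$ be the set of points of
$J$ at distance more than $\Lambda$ from $Z$.

\begin{lem}\label{lem:proj}
Let $t\in J^\circ$, and let $x=\sum_jx^{(j)}$ with $x^{(j)}\in E_j$. Then
$\|x^{(j)}\|_t\le d^2\|x\|_t$ for all $j$.
\end{lem}
\begin{proof}
Let $v\in E_j$ with $\|v\|_t=1$, and let $\ell=dF(v)/(dF(v)\cdot v)$. By
convexity, $dF(v)\cdot v\ge e^t$ and $|\ell|\le\|\cdot\|_t$. We claim that
\begin{equation}\label{eq:divide}
|\ell(w)|\le\frac{\|w\|_t}{10d^3}\qquad
\text{if $w\in E_i$ and $i$ does not divide $j$.}
\end{equation}
We may assume that $\|w\|_t=1$. Let $c_k$ be the coefficient of $a^kb$ in
$F(av+bw)$, so that $dF(v)\cdot w=\sum_{k<d}c_k$. Let $s=\pm\Lambda'$. By
\eqref{eq:pure} and Lemma \ref{lem:norm}, the vectors $e^{s/j}v$ and
$e^{s/i}w$ have norm at most $2d^2$ at the level $t+s$. Hence
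\[
0\le F(ae^{s/j}v+be^{s/i}w)\le e^{t+s}\qquad
\text{for }|a|,|b|\le1/(4d^2).
\]
Markov's inequality in each variable gives
\[
|c_k|\le(4d^4)^d\,e^t\,e^{s(1-k/j-1/i)} .
\]
As $i$ does not divide $j$, the number $1-k/j-1/i$ is not zero. Its absolute
value is therefore at least $1/d^2$. For the right sign of $s$, we get
$|c_k|\le e^t/(10d^4)$, which proves \eqref{eq:divide}.

Now let $x\neq0$ and $A=\max_i\|x^{(i)}\|_t/i^2$. We choose $j$ at which this
maximum is attained, and take $v=x^{(j)}/\|x^{(j)}\|_t$. Then
\[
Aj^2=\ell(x)-\sum_{i\ne j}\ell(x^{(i)})
\le\|x\|_t+A\sum_{i\mid j,\ i<j}i^2+\frac A{10}.
\]
The last sum is at most $j^2(\pi^2/6-1)\le\frac23j^2$. As $j\ge2$, we obtain
$A\le\|x\|_t$.
\end{proof}

\begin{prop}\label{prop:box}
If $J^\circ\ne\emptyset$, there are real linear coordinates
$\xi_1,\ldots,\xi_n$ and even integers $j_1,\ldots,j_n\in[2,d]$ such that the
norms $[z]_t=\max_k|\xi_k(z)|\,e^{-t/j_k}$ satisfy
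\[
P^{-1}[z]_t\le\|z\|_t\le P\,[z]_t\qquad
\text{for all $t\in J^\circ$ and $z\in\C^n$.}
\]
\end{prop}
\begin{proof}
We fix $t_0\in J^\circ$. On each $E_j$, we take Auerbach coordinates for the
norm $e^{t_0/j}\|\cdot\|_{t_0}$, and give them the exponent $j$. By
\eqref{eq:pure} and Lemma \ref{lem:norm}, the norms $e^{t/j}\|\cdot\|_t$ on
$E_j$, for $t\in J^\circ$, are within a factor $2d^2$ of each other. For real
$x$, the triangle inequality then gives $\|x\|_t\le2nd^2[x]_t$, and Lemma
\ref{lem:proj} gives $[x]_t\le2d^4\|x\|_t$. The complex case follows, since
$[z]_t=\max_\vartheta[\re(e^{\ii\vartheta}z)]_t$.
\end{proof}

\section{Finite convergence in polynomial degree}\label{sec:finite}

In this section, we construct a separating map for a normalized convex
polynomial $f$, and deduce the degree bound. We keep the notation of Section
\ref{sec:convex} and set
\[
L=3d\log(4d^2P),\qquad\eta=\frac1{320\,d^6P^2},\qquad
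B=d\,\big(L+\log(1/\eta)\big).
\]

\begin{defn}
The set $\Tc$ of \emph{test functions} consists of the following real rational
functions:
\begin{itemize}
\item for each integer $t$ at distance at most $\Lambda+2L$ from $Z$, the
function $ye^{-t/2}$ and a system $\ell_{t,1},\ldots,\ell_{t,n}$ of Auerbach
coordinates for $\|\cdot\|_t$;
\item for each component $J$ with $J^\circ\neq\emptyset$, the functions
$\xi_k^{j_k}/\xi_i^{j_i}$ and $y/\xi_i^{j_i/2}$ $(1\le i,k\le n)$, formed with
the coordinates of Proposition \ref{prop:box}.
\end{itemize}
\end{defn}

Let $\Omega$ be the chart of $f$ on which none of the coordinates $\xi_i$
vanishes. Each $R\in\Tc$ is a quotient $a_R/b_R$ of elements of $\Ac_d$, where
$b_R$ has no zero on $\Omega$. We define the real map
\begin{equation}\label{eq:Phi}
\Phi=\bigotimes_{R\in\Tc}\ \bigotimes_{\nu\in\Z,\ |\nu|\le2B}(b_R,\,2^\nu a_R).
\end{equation}

\begin{lem}\label{lem:steady}
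Let $\gamma$ be a path in $\Omega$ joining two conjugate points, such that
$\Phi(\gamma)$ has diameter less than $\eta/6$. Let $R\in\Tc$, and let
$p\in\gamma$ with $|R(p)|\le e^B$. We set $\rho=\max(|R(p)|,e^{-B})$. Then
\[
|R(q)-R(p)|\le\eta\rho\quad\text{for all }q\in\gamma,\qquad
|\im R(p)|\le\eta\rho .
\]
\end{lem}
\begin{proof}
We choose $|\nu|\le2B$ such that $\frac12\le2^\nu\rho\le1$, and set
$w=2^\nu R(p)$ and $w'=2^\nu R(q)$. By \eqref{eq:tensor},
\[
|w-w'|\le\frac\eta6\sqrt{1+|w|^2}\sqrt{1+|w'|^2}
\le\frac\eta6\sqrt2\,\big(\sqrt2+|w-w'|\big).
\]
Hence $|w-w'|\le\eta/2$, which gives the first inequality. The values of $R$
at the two ends of $\gamma$ are conjugate. Their mean is real and lies within
$\eta\rho$ of $R(p)$, which gives the second.
\end{proof}

\begin{prop}\label{prop:separating}
The map \eqref{eq:Phi} is $(\eta/6)$-separating.
\end{prop}
\begin{proof}
Suppose that there is a path $\gamma:[0,1]\to\Omega$ as in Lemma
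\ref{lem:steady}. We will find a point $p=(z,y)\in\gamma$, with $z=x+\ii v$
and $x\ne0$, such that the level $t^*=\log f(x)$ has two properties:
\begin{itemize}
\item[(a)] $\|v\|_{t^*}\le1/(32d^4)$;
\item[(b)] some $R\in\Tc$ satisfies $R(p)=\pm ye^{-\tau/2}$, with $\tau$ real
and $|\tau-t^*|\le L$.
\end{itemize}
This leads to a contradiction. Indeed, by (a) and Lemma \ref{lem:positive},
the number $y^2=-f(z)$ lies within $\frac12e^{t^*}$ of $-e^{t^*}$. By (b), we
then have $e^{-B}\le|R(p)|\le e^B$ and $|\im R(p)|\ge\frac12|R(p)|$. This is
excluded by Lemma \ref{lem:steady}.

We will use twice the following consequence of Lemmas \ref{lem:norm}(3) and
\ref{lem:positive}:
\begin{equation}\label{eq:level}
(2P)^{-1}\le\|x\|_t\le2P\quad\Longrightarrow\quad
|t-t^*|\le|t-\sigma(x)|+|\sigma(x)-t^*|\le\tfrac23L .
\end{equation}

\smallskip
\emph{First case: some point $p=(z,y)$ of $\gamma$ has its level $\sigma(z)$
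at distance at most $\Lambda+L$ from $Z$.}

Let $t$ be an integer with $|t-\sigma(z)|\le L$. The coordinates $\ell_{t,k}$
belong to $\Tc$. We have $|\ell_{t,k}(z)|\le\|z\|_t$ and
$e^{-L}\le\|z\|_t\le e^L$. So Lemma \ref{lem:steady} gives
\[
\|v\|_t\le\sum_k|\im\ell_{t,k}(z)|\le n\eta\,\|z\|_t .
\]
As $\|x\|_t\le\|z\|_t\le\|x\|_t+\|v\|_t$, we deduce that
\begin{equation}\label{eq:case1}
\tfrac12\|z\|_t\le\|x\|_t\le\|z\|_t,\qquad\|v\|_t\le2n\eta\,\|x\|_t .
\end{equation}
For $t=\lfloor\sigma(z)\rfloor$, this yields $\frac12\le\|x\|_t\le e$. By
\eqref{eq:level}, the integer $\tau=\lfloor t^*\rfloor$ satisfies
$|\tau-\sigma(z)|\le\frac23L+2\le L$. We can thus apply \eqref{eq:case1} with
$t=\tau$. With Lemmas \ref{lem:norm}(2) and \ref{lem:positive}, we get
\[
\|v\|_{t^*}\le\|v\|_\tau\le2n\eta\,e\,\|x\|_{t^*}\le8e\,nd^2\eta\le1/(32d^4).
\]
This proves (a), and (b) holds with $R=ye^{-\tau/2}$.

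\smallskip
\emph{Second case: the levels of all the points of $\gamma$ are at distance
more than $\Lambda+L$ from $Z$.}

By continuity, these levels lie in a single component $J$, and every number
within $L$ of one of them lies in $J^\circ$. We use the coordinates $\xi_k$
attached to $J$, and write $\xi_k(s)$ for their values at $\gamma(s)$. We
choose $i$ such that $|\xi_i(0)|^{j_i}$ is maximal. The test functions
$R_k=\xi_k^{j_k}/\xi_i^{j_i}$ have modulus at most $1$ at $\gamma(0)$. By
Lemma \ref{lem:steady}, they have modulus at most $2$ on $\gamma$.

Let $\zeta_0:[0,1]\to\C$ be continuous with $e^{\zeta_0(s)/j_i}=\xi_i(s)$. The
ends of $\gamma$ being conjugate, we have
$\zeta_0(1)=\overline{\zeta_0(0)}+2\pi\ii\,j_im$ for some $m\in\Z$. We set
\[
\zeta=\zeta_0-\pi\ii\,j_im,\qquad u_k(s)=\xi_k(s)\,e^{-\zeta(s)/j_k}.
\]
As $j_i$ is even, $e^{\zeta}=\xi_i^{j_i}$. We thus have
\[
\zeta(1)=\overline{\zeta(0)},\qquad u_k(1)=\overline{u_k(0)},\qquad
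u_i=\pm1,\qquad u_k^{j_k}=R_k\circ\gamma .
\]
By the intermediate value theorem, there is $s_0$ such that
$\tau=\zeta(s_0)$ is real. We take $p=(z,y)=\gamma(s_0)$.

Let us show that $z$ is almost real. If $|R_k(p)|<e^{-B}$, then
$|u_k(s_0)|\le e^{-B/d}$. Otherwise, Lemma \ref{lem:steady} shows that
$R_k/R_k(p)$ stays within $\eta$ of $1$ on $\gamma$. By continuity,
$u_k/u_k(s_0)$ is its principal $j_k$-th root, which also stays within $\eta$
of $1$. The real number $\frac12(u_k(0)+u_k(1))$ is then within
$\eta|u_k(s_0)|$ of $u_k(s_0)$. Since $\xi_k(z)=u_k(s_0)e^{\tau/j_k}$, we have
in both situations
\begin{equation}\label{eq:case2}
|\xi_k(v)|\le\eta\,|\xi_k(z)|+e^{\tau/j_k-B/d}.
\end{equation}

Next, we locate the levels. As $u_i=\pm1$ and $|u_k|\le2$, both $[x]_\tau$ and
$[z]_\tau$ lie in $[1,2]$. By Proposition \ref{prop:box},
$P^{-1}\le[z]_{\sigma(z)}\le P$. The slopes of $t\mapsto\log[z]_t$ are at most
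$-1/d$, so that $|\tau-\sigma(z)|\le d\log(2P)\le L/3$. Hence
$\tau\in J^\circ$ and $P^{-1}\le\|x\|_\tau\le2P$. By \eqref{eq:level}, we get
$|\tau-t^*|\le\frac23L$. It follows that $t^*\in J^\circ$, and that (b) holds
with $R=y/\xi_i^{j_i/2}$.

Finally, $e^{L-B/d}=\eta$, so that \eqref{eq:case2} gives
\[
[v]_{t^*}\le\eta\,[z]_{t^*}+\eta\le\eta\,\big([x]_{t^*}+[v]_{t^*}+1\big).
\]
By Proposition \ref{prop:box} and Lemma \ref{lem:positive}, we have
$[x]_{t^*}\le4d^2P$. Therefore
\[
\|v\|_{t^*}\le P\,[v]_{t^*}\le10\,\eta\,d^2P^2=1/(32d^4),
\]
which proves (a).
\end{proof}

We can now state the main result. We no longer assume that $f$ is normalized.

\begin{thm}\label{thm:main}
There is an absolute constant $C_0$ such that every non-negative convex
polynomial $f\in\R[x_1,\ldots,x_n]$ of degree at most $d$ satisfies
\[
\mu(f)\le T(n,d):=\big\lceil C_0\,n^9d^{35}\log^2(nd)\big\rceil .
\]
\end{thm}
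\begin{proof}
Suppose first that $f$ is normalized, and let $\lambda=\log(nd)$. We have
\[
\Lambda=O(d^3\lambda),\quad L=O(d\lambda),\quad B=O(d^2\lambda),\quad
\eta^{-1}=O(n^2d^{14}).
\]
As $|Z|\le nd/2$, there are $O(n^2d^4\lambda)$ test functions of the first kind
and $O(n^3d)$ of the second. The map \eqref{eq:Phi} has degree
$D\le d\,(4B+1)\,|\Tc|=O(n^3d^7\lambda^2)$. By Proposition
\ref{prop:separating} and Theorem \ref{thm:criterion},
\[
\mu(f)=O(n^2D\,\eta^{-2}+nd)=O(n^9d^{35}\lambda^2).
\]

In general, let $\epsilon>0$. The polynomial
$f^\epsilon=f+\epsilon(|x|^2+|x|^d)$ has a positive definite Hessian and a
positive definite leading form. It attains its minimum $c\ge0$ at some point
$a$, and $f^\epsilon(x+a)-c$ is convex and normalized. By Remark
\ref{rem:closed}, we have $\mu(f^\epsilon)\le T(n,d)$, and this inequality
passes to the limit $\epsilon\to0$.
\end{proof}

\section{Consequences}\label{sec:cons}

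We apply Theorem \ref{thm:main} to three classes of problems.

\subsection{Convex programs}
In the following statement, the case $k=0$ of global optimization is allowed.
Affine equality constraints can be eliminated beforehand.

\begin{thm}\label{thm:program}
In Problem \eqref{problem}, let $f$ be convex and let the $g_j$ be concave.
Suppose that $f^*>-\infty$, and that all the $g_j$ are positive at some common
point. Then there are $\lambda_j\ge0$, $h\in\Sigma_{T(n,d)}\setminus\{0\}$ and
$s_0\in\Sigma_{T(n,d)+d/2}$ such that
\[
h\,(f-f^*)=s_0+\sum_j\lambda_j\,h\,g_j .
\]
In particular, for all $t\ge T(n,d)+d/2$, we have $f_t^{mul}=f^*$ and the
supremum defining $f_t^{mul}$ is attained.
\end{thm}
\begin{proof}
By Lagrange duality \cite[Theorem 28.2]{Rock}, there are $\lambda_j\ge0$ such
that $f-f^*-\sum_j\lambda_jg_j$ is non-negative on $\R^n$. This polynomial is
convex, and Theorem \ref{thm:main} gives the identity. Hence
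$f_t^{mul}\ge f^*$. The closed convex set $S$ has an interior point, so it is
the closure of its interior, and $f_t^{mul}\le f^*$.
\end{proof}

\subsection{Infeasible systems}
The failure of strict feasibility is certified in the same degree.

\begin{thm}\label{thm:alternative}
Let $g_1,\ldots,g_k$ be concave polynomials of degree at most $d$. The system
$g_1>0,\ldots,g_k>0$ has no real solution if and only if
\[
s_0+h\sum_j\lambda_jg_j=0
\]
for some sum of squares $s_0$, some $h\in\Sigma_{T(n,d)}\setminus\{0\}$, and
some $\lambda_j\ge0$ which are not all zero.
\end{thm}
\begin{proof}
The set of solutions is open. If it is not empty, it contains a point where
$h>0$, and the identity fails there. If it is empty, then by
\cite[Theorem 21.1]{Rock} there are $\lambda_j\ge0$, not all zero, such that
the convex polynomial $-\sum_j\lambda_jg_j$ is non-negative. We apply Theorem
\ref{thm:main} to it.
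\end{proof}

\subsection{Composite objectives}
The bound passes to convex functions of polynomials. These are not convex in
general, and their minimizers can form any real algebraic set.

\begin{thm}
Let $G$ be a non-negative convex polynomial of degree at most $d$ in $N$
variables, and let $p_1,\ldots,p_N\in\R[\xx]$ have degree at most $r$. Then
$\mu(G(p_1,\ldots,p_N))\le r\,T(N,d)$.
\end{thm}
\begin{proof}
Let $h$ be the multiplier of $G$ given by Theorem \ref{thm:main}, and let
$p=(p_1,\ldots,p_N)$. For $c$ in a dense subset of $\R^N$, the polynomial
$h(p+c)$ is not zero, and it is then a multiplier of $G(p+c)$. We let $c$ tend
to $0$ and use Remark \ref{rem:closed}.
\end{proof}

\section{Examples}\label{sec:ex}

The examples below show the role of the multiplier, of the weighted
coordinates and of the paths.

\begin{example}
Let $q$ be a convex form which is not a sum of squares, such as the quartic of
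\cite{Saunderson}. If $h$ and $hq$ are sums of squares, then $h(0)=0$, since
otherwise the lowest degree part $h(0)\,q$ of $hq$ would be a sum of squares.
Translating $q$, we see that no finite list of multipliers works for all convex
polynomials of this size (compare with \cite{Rez05}).

Now consider $q+\epsilon|x|^2$, whose Hessian is positive definite everywhere.
As the cones $\Sigma_t$ are closed, the infimum of the integers $m$ for which
$(1+|x|^2)^m(q+\epsilon|x|^2)$ is a sum of squares tends to infinity as
$\epsilon\to0$. By Theorem \ref{thm:main}, the number $\mu(q+\epsilon|x|^2)$
stays bounded.
\end{example}

\begin{example}
Let $f=\epsilon x_1^2+x_1^4+x_2^2+x_2^4$, with $\epsilon>0$ small. The
exponents $j_t$ of the two coordinate axes are $(2,2)$ for $t<2\log\epsilon$,
$(4,2)$ for $2\log\epsilon<t<0$, and $(4,4)$ for $t>0$. The middle interval
can be arbitrarily long. Using linear test functions at each of its levels
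would make the degree depend on $\epsilon$. Away from its ends, the four
functions $x_1^4/x_2^2$, $x_2^2/x_1^4$, $y/x_1^2$ and $y/x_2$ treat all its
levels at once.
\end{example}

\begin{example}
Consider the convex form $f=x_1^4+3x_1^2x_2^2+x_2^4$ and the point
$p=((1,\ii),1)$ of $y^2+f=0$. The functions $x_2^4/x_1^4$, $y/x_1^2$ and
$y/x_2^2$ are real at $p$, so they do not distinguish $p$ from $\bar p$.
However, along any path from $p$ to $\bar p$, the ratio $x_2/x_1$ goes from
$\ii$ to $-\ii$. Its fourth power must then leave the open disc of radius $1$
centred at $1$. This is the kind of separation which Theorem
\ref{thm:criterion} turns into a sum of squares.
\end{example}

\end{document}
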